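\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}

\title{Escape from the boundary in spatial Markov population processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
When a few mutants invade a large, well mixed population, their descendants follow the deterministic equations after a random delay, which is settled during an early branching phase. If the population is spread over a line of colonies of size $N$, the branching phase never ends, because there are always colonies that the mutants have only just reached. We determine the resulting delay for Markov population processes of Fisher--KPP type. The population follows the deterministic travelling wave, and the centred position of this wave converges, on the time scale $(\log N)^3$, to an explicit L\'evy process. The genealogy at the front converges to the Bolthausen--Sznitman coalescent. The long term speed falls short of the deterministic speed by a constant multiple of $(\log N+3\log\log N+K_*)^{-2}$, with an error $o((\log N)^{-3})$, and we identify $K_*$. This proves, for these models, the description predicted by Brunet, Derrida, Mueller and Munier, and adds a further term to their formula for the speed.
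\end{abstract}

\section{Introduction}

Fisher's (1937) advantageous gene, spreading along a coastline, has a simple stochastic counterpart. At each $i\in\mathbb Z$ there is a colony of $N$ individuals, of whom $X_i$ are mutants and the rest are of wild type. With $e_i$ denoting the coordinate vectors, and with $r,\beta>0$, the transitions are
\begin{equation}\label{rates}
\begin{array}{lcl}
X\to X+e_i &\text{at rate}& (r+\beta)X_i(1-X_i/N);\\
X\to X-e_i &\text{at rate}& rX_i(1-X_i/N);\\
X\to X-e_i+e_j &\text{at rate}& X_i(1-X_j/N),\quad j=i\pm1.
\end{array}
\end{equation}
The first two give a Moran model with selection in each colony. The third results from letting each pair of individuals in adjacent colonies change places at rate $1/N$. Suppose that a fixed number $Z_0$ of mutants are placed in colony $0$. We ask how far their descendants have spread after a long time, how random that distance is, and how those in front are related.

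We treat the more general processes in which the first two rates are $Ng^+(X_i/N)$ and $Ng^-(X_i/N)$. Write $u_i:=X_i/N$, $f:=g^+-g^-$ and $\Delta u_i:=u_{i+1}+u_{i-1}-2u_i$. Then
\begin{equation}\label{stoch}
du_i=\{\Delta u_i+f(u_i)\}\,dt+dM_i,
\end{equation}
where the martingales $M_i$ have quadratic variation of order $t/N$. Without them, \eqref{stoch} is the lattice Fisher--KPP equation.

For a single colony, Whittle (1955) and Kendall (1956) proposed that such a process behaves first like a branching process and then deterministically. Barbour, Hamza, Kaspi and Klebaner (2015) proved this for a wide class of finite dimensional processes. They showed that what survives of the initial randomness is a time shift, given by the logarithm of a branching process limit $W$. Later developments include Barbour, Chigansky and Klebaner (2016), Bansaye, Erny and M\'el\'eard (2024) and Billiard et al.\ (2026). In these papers the mutants leave the boundary once. In space they have to leave it in every colony, and the speed of the invasion is governed by the colonies in which they are fewest.

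Brunet and Derrida (1997) argued that the speed is therefore reduced by an amount of order $(\log N)^{-2}$. Brunet, Derrida, Mueller and Munier (2006, 2007) refined the argument by allowing for rare individuals who get far ahead. They made three predictions for noisy fronts of this kind: that $\log N$ should be replaced by $\log N+3\log\log N$ in the correction to the speed; that the position fluctuates on the time scale $(\log N)^3$, with cumulants proportional to $n!\,\zeta(n)$; and that the genealogy on that scale is the Bolthausen--Sznitman coalescent.

The leading correction was proved by B\'erard and Gou\'er\'e (2010) for a branching random walk in which the $N$ rightmost particles are kept, and by Mueller, Mytnik and Quastel (2011) for the Fisher--KPP equation with white noise. The error in the latter paper is $O(\log\log N/(\log N)^3)$, which is the order of the predicted second term. The closest results to ours concern branching Brownian motion. Berestycki, Berestycki and Schweinsberg (2013) obtained the coalescent when particles are killed at a linear barrier, and Maillard (2016) obtained the L\'evy fluctuations when the $N$ rightmost particles are kept. In those models a global rule of selection takes the place of density dependence. For a locally regulated model with bistable drift, where the behaviour is different, Etheridge and Penington (2022) obtained Kingman's coalescent. As far as we know, none of the three predictions has previously been proved for a locally regulated population. We prove all three for the processes described above.

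\subsection{Assumptions}

We assume that $g^+$ and $g^-$ are non-negative and twice continuously differentiable on $[0,1]$, and that they vanish at $0$ and $1$. We write
\[
f(u)=u\{\beta-h(u)\},\qquad \beta:=f'(0),\qquad b:=(g^+)'(0),
\]
and suppose that $0<\beta<b$ and that $h'>0$ on $[0,1]$. The mutant who gives birth or dies is chosen uniformly from those in the colony. All initial states have $u_i=0$ for all large $i$, and either $u_i=0$ or $u_i=1$ for all sufficiently negative $i$. The process is monotone: two copies started in ordered states can be coupled so as to stay ordered.

Let $\Lambda(\theta):=2\cosh\theta-2+\beta$, and let $\la>0$ minimize $\Lambda(\theta)/\theta$. Set
\[
c_*:=\Lambda(\la)/\la=2\sinh\la,\qquad \sigma^2:=2\cosh\la,\qquad
\rho:=\frac{\pi^2\sigma^2}{\la},\qquad \kappa:=\frac{\la c_*}{3\sigma^2}.
\]
There are decreasing travelling waves $U$ and $V$, unique up to translation, such that
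\begin{align*}
c_*U'+\Delta U+f(U)&=0,& U(-\infty)&=1,& U(\infty)&=0;\\
c_*V'+\Delta V+\beta V-bV^2&=0,& V(-\infty)&=\beta/b,& V(\infty)&=0,
\end{align*}
and both are of the form $e^{-(\la+o(1))x}$ as $x\to\infty$ (Zinner, Harris and Hudson 1993; Chen and Guo 2003; Carr and Chmaj 2004). The wave $V$ belongs to the branching random walk that approximates the mutants when they are rare. Appendix~\ref{waves} shows that the translations can be chosen so that, as $x\to\infty$,
\begin{equation}\label{tails}
U(x)=A_Uxe^{-\la x}+O(e^{-\la'x}),\qquad V(x)=A_Vxe^{-\la x}+O(e^{-\la'x}),
\end{equation}
for constants $A_U,A_V>0$ and $\la'>\la$. These expansions can be differentiated, and
\begin{equation}\label{moments}
\int e^{\la x}Uh(U)\,dx=\tfrac12A_U\sigma^2,\qquad \int xe^{\la x}Uh(U)\,dx=\tfrac16A_Uc_*.
\end{equation}

\subsection{Main results}

Let $L=L_N$ be the large root of the first equation below, and define $c=c_N$ by the second:
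\begin{equation}\label{Ldef}
NL^3e^{-\la L}=\frac{2\pi^2}{A_UA_V},\qquad c:=c_*-\frac{\pi^2\sigma^2}{2\la L^2}.
\end{equation}
Thus $\la L=\log N+3\log\log N+O(1)$. Let $Y$ be the L\'evy process with $Y(0)=0$ and $\ex e^{p\la Y(s)}=e^{s\Psi(p)}$ for $\operatorname{Re}p<1$, where
\begin{equation}\label{Psi}
\Psi(p):=-\rho p\Bigl\{\frac{\Gamma'(1-p)}{\Gamma(1-p)}+\kappa\Bigr\}
=\rho(\gamma-\kappa)p+\rho\int_0^\infty\frac{(e^{py}-1-py)e^{-y}}{(1-e^{-y})^2}\,dy,
\end{equation}
and $\gamma$ is Euler's constant. Then $Y(1)$ has mean $\mu:=\rho(\gamma-\kappa)/\la$. Its $n$-th cumulant, for $n\ge2$, is $\rho\, n!\,\zeta(n)\la^{-n}$, as predicted. Let $W\ge0$ be independent of $Y$, with
\begin{equation}\label{Wdef}
\ex\exp\{-e^{-\la a}W\}=(1-V(a))^{Z_0},\qquad a\in\mathbb R;
\end{equation}
the existence of $W$ follows from our proof.

\begin{thm}\label{main}
Suppose that initially there are $Z_0\ge1$ mutants, all in colony $0$, and let $E_N$ be the event that mutants are still present at time $L^2$. Then $\pr[E_N]\to1-(1-\beta/b)^{Z_0}$. There is an adapted process $Y_N$ such that, conditional on $E_N$, for each $s>0$ and with $t=sL^3$,
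\[
\sup_{i\ge ct-2L}\bigl|u_i(t)-U(i-ct+L-Y_N(t))\bigr|\ \to\ 0\quad\text{in probability}.
\]
Conditional on $E_N$, the finite dimensional distributions of $(Y_N(sL^3),\,s>0)$ converge to those of $(\la^{-1}\log W+Y(s),\,s>0)$, conditional on $W>0$.
\end{thm}

The logarithm of a branching limit thus appears just as it does in a single colony, but now only as the starting point of the shift. The next theorem lets $t\to\infty$ with $N$ fixed. The two ends of the front are
\[
R^+(t):=\max\{i: u_i(t)>0\},\qquad R^-(t):=\max\{i: u_j(t)=1\text{ for all }j\le i\}.
\]

\begin{thm}\label{speed}
There are numbers $\varepsilon_N\to0$ such that, if $R^-(0)$ and $R^+(0)$ are finite, then almost surely
\[
c+\frac{\mu-\varepsilon_N}{L^3}\ \le\ \liminf_{t\to\infty}\frac{R^-(t)}t\ \le\ \limsup_{t\to\infty}\frac{R^+(t)}t\ \le\ c+\frac{\mu+\varepsilon_N}{L^3}.
\]
That is, the speed of the front is
\[
c_*-\frac{\pi^2\sigma^2\la}{2(\log N+3\log\log N+K_*)^2}+o\bigl((\log N)^{-3}\bigr),\qquad
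K_*:=\gamma-\kappa+\log\frac{A_UA_V}{2\pi^2\la^3}.
\]
\end{thm}

\begin{thm}\label{gene}
In the setting of Theorem~\ref{main}, and conditional on $E_N$, sample $n$ mutants at random from colony $\lfloor csL^3-L\rfloor$ at time $sL^3$. Let $\Pi_N(s')$ be the partition of the sample according to ancestors at time $(s-s')L^3$. Then the finite dimensional distributions of $(\Pi_N(s'),\,0<s'<s)$ converge to those of the Bolthausen--Sznitman coalescent in which any given $m$ out of $j$ blocks merge at rate $\rho\,(m-2)!\,(j-m)!/(j-1)!$.
\end{thm}

In the example \eqref{rates}, we have $h(u)=\beta u$, $b=r+\beta$ and $V=\beta U/(r+\beta)$. To the accuracy of Theorem~\ref{speed}, the speed therefore depends on $N$ and $r$ only through $N\beta/(r+\beta)$, the colony size multiplied by the chance that one mutant becomes established.

\subsection{The method}

We never analyse an individual excursion ahead of the front. Instead we use a product $\prod(1-\varphi(x))$ over the positions of the mutants. The function $\varphi$ is the wave $V$ near the leading mutants, and an exponential multiplied by a sine behind them. The equation for $V$ accounts for all the excursions at once, and the only drift that remains comes from the crowded colonies, where the evolution is nearly deterministic. Translates of this one product give tightness, show that the profile is usually in equilibrium, and determine the limit.

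Several ingredients are borrowed. Product martingales built from travelling waves go back to McKean (1975) and Neveu (1988). The sine weight comes from Brunet and Derrida (1997) and Berestycki et al.\ (2013). A wave matched to a sine appears in Derrida and Simon (2007), Berestycki, Berestycki and Schweinsberg (2011) and Hallatschek (2011), and Maillard and Schweinsberg (2022) use Laplace transforms to derive a limit for branching Brownian motion with absorption. The view of the crowded region as an absorbing boundary is that of Hamel et al.\ (2013).

Section~\ref{det} treats the region in which the noise can be ignored, and Section~\ref{branch} the leading mutants. The three theorems are proved in Sections \ref{delay}, \ref{speedsec} and~\ref{genesec}.

\section{The deterministic solutions}\label{det}

Put $k:=\pi/L$, $\ell:=(\log L)^2$ and $t_1:=L^{9/4}$, and note that $\la(c_*-c)=\sigma^2k^2/2$. We work in a moving frame, writing
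\[
x_i=x_i(t):=i-ct-x^0,\qquad w_i:=e^{\la x_i}u_i .
\]
All estimates are for large $N$. They are uniform in the real offset $x^0$, and in the initial state subject to the bounds stated. Constants $C$ depend only on $g^\pm$; constants $C_K$ may also depend on $K$ and on other fixed parameters. A quantity is \emph{negligible} if it is $O(L^{-n})$ for every $n$, as are $e^{-\la\ell}$ and all negative powers of $N$. By \eqref{Ldef},
\begin{equation}\label{conv}
X_ie^{\la(x_i-L)}=\frac{2\pi^2}{A_UA_V}L^{-3}w_i .
\end{equation}

Equation \eqref{stoch} becomes
\begin{equation}\label{weq}
dw_i=\bigl\{e^\la(w_{i-1}-w_i)+e^{-\la}(w_{i+1}-w_i)+(\tfrac12\sigma^2k^2-h(u_i))w_i\bigr\}dt+e^{\la x_i}dM_i .
\end{equation}
Let $\cA$ denote the generator of the process, including the time derivative. Then
\begin{equation}\label{lin}
\cA\sum_iw_ig(x_i)=\sum_iw_i\{\cL g(x_i)-h(u_i)g(x_i)\},
\end{equation}
where
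\begin{align}
\cL g(x)&:=e^\la g(x+1)+e^{-\la}g(x-1)+(\beta-2-\la c)g(x)-cg'(x)\notag\\
&\phantom{:}=\tfrac12\sigma^2\{g''(x)+k^2g(x)\}+O\Bigl(k^2|g'(x)|+\sup_{|y-x|\le1}|g'''(y)|\Bigr).\label{taylor}
\end{align}

Let $\Omega$ be the event that $|M_i(t)|\le N^{-2/5}$ for all $t\le L^{11}$ and all $|i-x^0|\le L^{12}$. By Doob's inequality, $\pr[\Omega^c]$ is negligible. On $\Omega$, the term $e^{\la x_i}M_i$ is negligible for $t\le L^4$ and $-L^4\le x_i\le L/3$. Subtracting it from $w_i$ leaves an absolutely continuous function that satisfies \eqref{weq}, without its last term, up to a negligible error. This is what we mean by ignoring the noise. Colonies with $x_i\le-\ell$ have $w_i\le e^{\la x_i}$, and contribute negligibly to the sums below.

The size of the population is monitored by
\[
D(t):=\sum_iX_i\,\omega(x_i-L),\qquad \omega(y):=(2+\la\max\{-y,0\})e^{\la y},
\]
and we set $\tau_K:=\inf\{t: D(t)>K\}$. Let $D^a$ be the same sum with $x_i-a$ in place of $x_i$, and let $D^+$ be the part of $D$ that comes from $x_i\ge L/8$. Since $\la/2\le\omega'/\omega\le\la$,
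\begin{equation}\label{shift}
e^{-\la a}D\le D^a\le e^{-\la a/2}D,\qquad a\ge0,
\end{equation}
and one transition multiplies $D$ by at most $\max\{2,e^\la\}$. If $D\le K$, then every mutant has $x_i\le L+C_K$, and
\begin{equation}\label{mass}
\sum_iw_i\le C_KL^3,\qquad \sum_{x_i\le L/2}w_i\le C_KL^2 .
\end{equation}
In particular, $u_i$ is then negligible for $x_i\ge\ell$.

\begin{lem}\label{L-mass}
On $\Omega$, for $t\le L^4$, we have $D(t)\le C\{D(0)+\sup_{s\le t}D^+(s)\}+o(1)$. If also $s\le t\le\tau_K$, then
\begin{equation}\label{absorb}
\int_s^t\sum_{|x_i|\le\ell}w_ih(u_i)\,dt'\ \le\ C_K(L^2+t-s).
\end{equation}
\end{lem}

\begin{proof}
Let $\chi\ge0$ be smooth, supported in $[-1/5,1/5]$, and equal to $\cos2\pi y$ on $[-1/6,1/6]$. By \eqref{taylor}, the function $g(x):=\chi(x/L)$ satisfies $|\cL g|\le CL^{-2}$ everywhere, and
\begin{equation}\label{decay}
\cL g\le-L^{-2}g\qquad\text{for }|x|\le L/8 .
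\end{equation}
Put $F:=L^{-2}\sum_iw_ig(x_i)$. Ignoring the noise and negligible terms, \eqref{lin} gives
\[
L^2F'\ \le\ -F+CD^+-\tfrac12\sum_{|x_i|\le\ell}w_ih(u_i).
\]
Both claims follow, because $F\le CD$ and $D\le CF+D^++o(1)$.
\end{proof}

\begin{lem}\label{L-reg}
Fix $\de>0$. On $\Omega$, for $L^2\le t<\tau_K\wedge L^4$ and $\de L\le x_i\le L/4$,
\[
w_i(t)\le C_KL\qquad\text{and}\qquad|w_{i+1}(t)-w_i(t)|\le C_K .
\]
\end{lem}

\begin{proof}
Let $p_s$ be the distribution at time $s$ of the walk that jumps by $\pm1$ at rates $e^{\pm\la}$. Its differences satisfy
\begin{equation}\label{kernel}
|\nabla^mp_s(z)|\le C(1+\sqrt s+|z-c_*s|)^{-m-1},\qquad m=0,1,2.
\end{equation}
To see this for $s\ge1$, centre the walk at $\lfloor c_*s\rfloor$. The $n$-th derivative of the Fourier transform of $\nabla^mp_s$ then has $L^1$ norm $O(s^{(n-m-1)/2})$, and we use $n=0$ and $n=m+1$. For $s\le1$, the bound follows from the Poisson tails.

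Let $\chi$ be smooth, supported in $[\de/4,1/3]$, and equal to $1$ on $[\de/2,3/10]$. Test \eqref{weq}, over $t-L^2\le s\le t$, against
\[
e^{\sigma^2k^2(t-s)/2}\,p_{t-s}(i-j)\,\chi(x_j(s)/L).
\]
The noise and the term in $h$ are negligible. The final value is $w_i(t)$, and the initial value is $O(L)$, by \eqref{mass} and \eqref{kernel}. What remains is the integral of $w_j(s)$ against a kernel of order $L^{-1}|\nabla p|+L^{-2}p$, supported where $\chi$ is not constant. There $|i-j-c_*(t-s)|$ is of order $L$, so the kernel is $O(L^{-3})$ and the integral is $O(L)$. Repeating the argument with $\nabla p$ in place of $p$ gains a factor $L^{-1}$.
\end{proof}

The next lemma shows that the crowded part of the front is determined by the population a little way ahead of it. Given $a\in\mathbb R$ and a time $t$, let
\[
\bar U_i(s):=U\bigl(x_i(s)-a+(c_*-c)(t-s)\bigr),\qquad z_i(s):=u_i(s)/\bar U_i(s)-1 .
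\]
Here $\bar U$ is the exact deterministic wave that equals $U(x_i-a)$ at time $t$.

\begin{lem}\label{L-front}
There is a constant $C_1$, depending only on $f$, with the following property. Fix $a$ and $0<\de\le1/8$, and let $\de L^2\le t\le L^4$ and $t':=t-\de L^2$. Then, on $\Omega$, for $-L\le x_i(t)\le\de L$ and for either choice of sign,
\[
\pm z_i(t)\ \le\ \sup_{\substack{t'\le s\le t\\ \de L\le x_j(s)\le\de L+1}}(\pm z_j(s))_+\ +\ C_1\de\sup_{x_j(t')\le\de L}|z_j(t')|\ +\ o(1).
\]
\end{lem}

\begin{proof}
Since $1/\bar U_j\le C_Ke^{\la L/8}$ in this region, the noise can be ignored, and
\[
z_j'=\sum_\pm\frac{\bar U_{j\pm1}}{\bar U_j}(z_{j\pm1}-z_j)-q_jz_j,\qquad
q_j:=u_j\frac{h(u_j)-h(\bar U_j)}{u_j-\bar U_j}\in[0,C].
\]
For the given path of $u$, apply the Feynman--Kac formula, using a walk run backwards in time from $(t,i)$ with jump rates $\bar U_{j\pm1}/\bar U_j$. Stop the walk when $x_j\ge\de L$, when $x_j\le-L^3$, or at time $t'$. The rates are bounded above and away from zero, so the second possibility has negligible probability. It remains to bound the probability of the third by $C_1\de$.

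The position $y$ of the walk relative to the wave increases at rate $c_*$, and jumps by $\pm1$ at rates $U(y\pm1)/U(y)$. Its mean drift tends to $c_*$ as $y\to-\infty$, and is asymptotic to $\sigma^2/y$ as $y\to\infty$, by \eqref{tails}. Choose $y_0$ so that the drift exceeds $c_*/2$ for $y\le-y_0$ and is positive for $y\ge y_0$. Take an increasing convex $C^1$ function that equals $e^{ny}$ for $|y|\le y_0+1$, is linear to the left of this interval, and is a strictly convex quadratic to its right. If $n$ is large enough, its drift is everywhere at least some positive constant. The expected time to reach $\de L$ is therefore at most $C(\de^2L^2+L)$, and Markov's inequality completes the proof.
\end{proof}

\begin{lem}\label{L-dom}
There is a $\de_*>0$ such that, on $\Omega$, $u_i(t)\le C_KU(x_i)$ whenever $x_i\le\de_*L$ and $t_1/2\le t<\tau_K\wedge L^4$.
\end{lem}

\begin{proof}
Let $m(t):=\sup_{x_i\le\de_*L}u_i/U(x_i)$, so that $m(t)\le C_KL^2$ by \eqref{mass}. Apply Lemma~\ref{L-front} with $a=0$ and $\de=\de_*$, bounding the boundary term by Lemma~\ref{L-reg}. For $x_i<-L$, just use $u_i\le1$. The wave $\bar U$ moves by only $O(\de_*)$ relative to the frame. Hence, if $\de_*$ is small enough,
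\[
m(t)\le C_K+\tfrac12m(t-\de_*L^2),\qquad 2L^2\le t<\tau_K\wedge L^4 .
\]
Now iterate $O(\log L)$ times.
\end{proof}

\section{The branching approximation}\label{branch}

We first show that little of $D$ is usually carried by mutants close to $L$. Define
\[
\cT(t):=L^{-3/2}\sum_{x_i\ge0}w_i\{1+(L-x_i)_+\}^{-1/2}.
\]

\begin{lem}\label{L-tip}
If $D(0)\le K$, then $\ex\int_0^{t\wedge\tau_K}\cT(s)\,ds\le C_K(L^2+t)$.
\end{lem}

\begin{proof}
Let $g(d):=d/(1+\sqrt{d/L})$ for $d>0$. Writing $v:=\sqrt{d/L}$, we have
\[
0\le g\le d,\qquad 0\le g'\le1,\qquad g''=-\frac{3+v}{4Lv(1+v)^3},\qquad |g'''|\le C|g''|/d .
\]
Regard $g$ as a function of $x$ through $d=L+d_K-x$. If the constant $d_K$ is large enough, then $d$ is large in every occupied colony up to time $\tau_K$. There \eqref{taylor} gives $\cL g\le\frac14\sigma^2g''+Ck^2d$. Since $\sum_iw_id_i\le C_KL^3$ and $h\ge0$, it follows from \eqref{lin} that
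\[
\ex\int_0^{t\wedge\tau_K}\sum_iw_i|g''(d_i)|\,ds\ \le\ C_KL^3(1+k^2t).
\]
Finally, $|g''(d)|\ge(dL)^{-1/2}/C$ for $d\le2L$.
\end{proof}

We shall need approximate eigenfunctions of $\cL$. For small complex $z$,
\[
e^{-zx}\cL e^{zx}=\tfrac12\sigma^2(z^2+k^2)+(c_*-c)z+\tfrac16c_*z^3+O(z^4).
\]
For fixed $n\ge1$, take $z=\alpha_n+\mathrm{i}nk$, with $\alpha_n:=\{c_*n^2k^2/6-(c_*-c)\}/\sigma^2=O(k^2)$. This choice removes the terms of order $k^3$. Hence $s_n(x):=k^{-1}e^{\alpha_n(x-L)}\sin nkx$ satisfies
\begin{equation}\label{eigen}
\cL s_n=-\tfrac12\sigma^2k^2(n^2-1)s_n+O(k^3e^{\alpha_n(x-L)}).
\end{equation}

Now define
\[
\varphi(x):=\begin{cases}V(L-x),&x\ge L-\ell;\\ A_Ve^{\la(x-L)}s_1(x),&-\ell\le x\le L-\ell-1;\\ 0,&x\le-\ell-1,\end{cases}
\]
and fill each of the two gaps with a smooth convex combination of the adjacent expressions. Then $\varphi\le\beta/b<1$ and $|\varphi(x)|\le C\omega(x-L)$. For $a\in\mathbb R$, set
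\[
H_a(t):=\prod_i\{1-\varphi(x_i-a)\}^{X_i(t)},\qquad G(t):=-\log H_0(t),\qquad Y_N(t):=\la^{-1}\log G(t),
\]
with $Y_N:=-\infty$ if $G\le0$. The function $\varphi$ is negative only for $x<0$. Because $u_i\le1$, it follows that $H_a\le1+CL^{-3}$.

\begin{lem}\label{L-mg}
Fix $K$, $a$ and $\Theta$, and suppose that $D(0)\le K$. Then $\cA H_a=H_a(L^{-3}Q_a+\epsilon_a)$, where
\[
Q_a:=\frac{2\pi^2}{A_U}e^{-\la a}\sum_{|x_i|\le\ell}(x_i-a)w_ih(u_i)\ \ge\ -C,
\qquad \ex\int_0^{\Theta L^3\wedge\tau_K}|\epsilon_a|\,dt\to0 .
\]
Furthermore, if $T_N=o(L^3)$, then
\begin{equation}\label{short}
\ex\int_0^{T_N\wedge\tau_K}|\cA H_a|\,dt\ \to\ 0 .
\end{equation}
\end{lem}

\begin{proof}
Each mutant moves to each adjacent colony at rate $1$. It gives birth at rate $b+O(u_i)$ and dies at rate $b-\beta+O(u_i)$, and the difference of these two rates is $\beta-h(u_i)$. Hence, with $\cE\varphi:=-c\varphi'+\Delta\varphi+\beta\varphi-b\varphi^2$,
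\begin{equation}\label{gen}
\frac{\cA H_a}{H_a}=\sum_iX_i\Bigl\{-\frac{\cE\varphi}{1-\varphi}+h(u_i)\varphi\Bigr\}(x_i-a)+O(N^{-1}D^2).
\end{equation}
The remainder collects the terms of order $X_iu_i\varphi^2$, and the cross terms that arise when two mutants change places.

Write $d=L-x$. Where $\varphi$ coincides with the wave, $\cE\varphi=(c_*-c)\varphi'$. Near $d=\ell$, we have $s_1=d+O(k^2\ell^3)$. By \eqref{tails}, the two expressions for $\varphi$ therefore agree there to within $O(k^2\ell^3e^{-\la d})$, as do their derivatives. For larger $d$ we use \eqref{eigen}, and $e^{\la d}\varphi^2$ is negligible. Thus
\[
|\cE\varphi|\le Ck^2\ell^3e^{-\la d}\quad(d\le\ell+2);\qquad
|\cE\varphi|\le Ck^3e^{-\la d}\quad(d>\ell+2,\ x>1-\ell),
\]
and the region $x\le1-\ell$ contributes negligibly to \eqref{gen}. By \eqref{conv}, the terms in $\cE\varphi$ sum, before $\tau_K$, to at most
\[
C_K\bigl(\ell^{7/2}L^{-7/2}\,\cT+\ell^{-1}L^{-3}\bigr).
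\]
By Lemma~\ref{L-tip}, the expected integral of this up to $\Theta L^3\wedge\tau_K$ tends to zero.

The terms in $h$ with $|x_i|>\ell$ are negligible. For the others, $s_1(x_i-a)=(x_i-a)\{1+O(1/L)\}$, and \eqref{conv} yields $L^{-3}Q_a$. By \eqref{absorb}, the error has integral $O(\ell/L)$ on $\Omega$. All terms are bounded by a power of $L$ before $\tau_K$, so that $\Omega^c$ can be disregarded. The bound $Q_a\ge-C$ holds because $u_i\le1$.

For \eqref{short}, note that on $\Omega$ the integral of $L^{-3}|Q_a|$ up to $t_1\wedge\tau_K$ is $O(\ell t_1/L^3)$, by \eqref{absorb}. From then until $\tau_K\wedge L^4$, Lemma~\ref{L-dom} gives $|Q_a|\le C_K$.
\end{proof}

These estimates already show that the population cannot get far ahead of the frame.

\begin{prop}\label{P-tight}
For any $K_0$ and $\Theta$, there are $C',\eta>0$ such that, if $N$ is large and $D(0)\le K_0$,
\[
\pr[\tau_K\le\Theta L^3]\le C'K^{-\eta}\qquad\text{for all }K\ge1 .
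\]
\end{prop}

\begin{proof}
Suppose first that $D(0)\le\de_0\le1$. Let $\tau'$ be the first time at which $H_0\le1-\de_1$. Applying Lemma~\ref{L-mg} to $1-H_0$, stopped at $\tau'\wedge\tau_1\wedge\vartheta L^3$, gives
\begin{equation}\label{stop}
\de_1\pr[\tau'\le\tau_1\wedge\vartheta L^3]\le C(\de_0+\vartheta)+o(1).
\end{equation}
Up to and including time $\tau_1$, all mutants have $x_i\le L+1$. On $[L/8,L+1]$ we have $\omega(x-L)\le C\varphi(x)$, so that $D^+\le CG+o(1)$. Suppose that $\Omega$ occurs and that the event in \eqref{stop} does not. Then Lemma~\ref{L-mass} gives $D(t)\le C(\de_0+\de_1)$ for all $t\le\tau_1\wedge\vartheta L^3$. If this bound is less than $1$, then $\tau_1>\vartheta L^3$. Choosing first $\de_1$, and then $\de_0$ and $\vartheta$, small enough, we obtain $\pr[\tau_1>\vartheta L^3]\ge1/2$.

At time $\tau_1$, by \eqref{shift}, moving the frame forward by a fixed distance $a_0$ restores the condition $D\le\de_0$, and we start again. The probability that $n$ such stages are completed by time $\Theta L^3$ is at most the probability that a $\mathrm{Bi}(n,1/2)$ variable does not exceed $\Theta/\vartheta$. This is exponentially small in $n$. During the first $n$ stages, $D$ in the original frame is $O(e^{\la a_0n})$. One further shift at the outset allows for general $K_0$.
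\end{proof}

\section{The random delay}\label{delay}

The next proposition shows that, whatever the initial state, the population settles into a fixed shape well before it moves appreciably.

\begin{prop}\label{P-eq}
Suppose that $D(0)$ is bounded, and that $L^2\ll S_N\le T_N\ll L^3$. Fix $a\in\mathbb R$ and $\de>0$. The following statements hold with errors that tend to zero in probability, uniformly in $S_N\le t\le T_N$.
\begin{enumerate}
\item[(i)] $G(t)=G(S_N)+o(1)$ and $H_a(t)=\exp\{-e^{-\la a}G(t)\}+o(1)$.
\item[(ii)] $kw_i(t)=A_UG(t)\sin kx_i+o(1)$, uniformly in $\de L\le x_i\le L/4$.
\item[(iii)] If $S_N\ge t_1$, then $D^a(t)=(2\la/A_V)e^{-\la a}G(t)+o(1)$, and
\[
u_i(t)=U(x_i-Y_N(t))+o(1),
\]
uniformly in $x_i\ge-1/\de$. On the event $\{G(S_N)\ge\de\}$, this holds uniformly in $x_i\ge-L$.
\end{enumerate}
In addition,
\begin{equation}\label{initial}
\ex\exp\{-e^{-\la a}G(S_N)\}=H_a(0)+o(1).
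\end{equation}
\end{prop}

\begin{proof}
By Proposition~\ref{P-tight}, we may work up to $\tau_K$, and let $K\to\infty$ after $N\to\infty$. For small $\eta>0$, let $D_\eta$ be the part of $D$ that comes from $x_i\ge(1-\eta)L$. On $[\eta L,(1-\eta)L]$, the function $\varphi$ is negligible, and $\varphi(x-a)\sim e^{-\la a}\varphi(x)$. For $x\le\eta L$, we have $|\varphi(x)|\le C\eta\,\omega(x-L)$. Hence, when $D\le K$,
\begin{equation}\label{scale}
|\log H_a+e^{-\la a}G|\le C_K(\eta+D_\eta)+o(1).
\end{equation}

We begin by showing that the branching noise is small throughout $[L^2,T_N]$. Choose $s$ and $s'$ uniformly from $[0,L^2]$ and $[T_N,T_N+L^2]$, independently of the process. By Lemma~\ref{L-tip} and the Markov property, $\cT(s)$ and $\cT(s')$ are tight. Let $a':=-\la^{-1}\log2$. Since $D_\eta\le C\eta^{3/2}\cT$, it follows from \eqref{scale} that $H_0^2-H_{a'}\to0$ in probability at both $s$ and $s'$.

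Let $\langle H_0\rangle$ be the predictable quadratic variation of the martingale part of $H_0$, and let $[\,\cdot\,]_s^{s'}$ denote an increment between $s\wedge\tau_K$ and $s'\wedge\tau_K$. Using \eqref{short}, first for $H_0$ and then for $H_{a'}$, we find that
\[
\ex[\langle H_0\rangle]_s^{s'}=\ex[H_0^2]_s^{s'}+o(1)=\ex[H_0^2-H_{a'}]_s^{s'}+o(1)\le C\,\pr[\tau_K\le L^3]+o(1).
\]
Since $K$ is arbitrary, $\langle H_0\rangle(T_N)-\langle H_0\rangle(L^2)\to0$ in probability. Before $\tau_K$, $H_0$ is bounded away from zero. Lenglart's inequality and \eqref{short} thus give the first part of (i). Furthermore, births in colony $i$ contribute $H_0^2Ng^+(u_i)\varphi(x_i)^2$ to the rate of increase of $\langle H_0\rangle$. Therefore
\begin{equation}\label{qv}
\int_{L^2}^{T_N}\sum_iX_i\,\omega(x_i-L)^2\,dt\ \to\ 0\quad\text{in probability},
\end{equation}
the terms with $x_i<L/8$ being negligible.

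Next, we show that the higher modes die out. Choose $d_K$ so that all mutants have $x_i\le L+d_K-2$ before $\tau_K$, and put $G_n:=L^{-3}\sum_iw_is_n(x_i-d_K)$. Then $|G_n|\le C_K$, and \eqref{lin} and \eqref{eigen} give
\[
\cA G_n=-\tfrac12\sigma^2k^2(n^2-1)G_n+O\Bigl(k^3+\ell L^{-3}\sum_{|x_i|\le\ell}w_ih(u_i)\Bigr).
\]
By \eqref{absorb}, the remainder has integral $O(\ell/L)$ over any interval of length $L^2$. Up to negligible terms, the predictable quadratic variation of $G_n$ over $[L^2,T_N]$ is bounded by a multiple of the integral in \eqref{qv}. For each $n\ge2$, variation of constants now shows that $G_n\to0$ in probability, uniformly on $[S_N,T_N]$.

Let $y_i:=(x_i-d_K)/L$, and consider the positive measures on $[0,1]$ given by
\[
\nu_t:=\frac{2\pi}{A_UL^2}\sum_{y_i>0}w_i(t)\sin(\pi y_i)\,\de_{y_i}.
\]
Their masses are bounded before $\tau_K$. We have just shown that $\int(\sin n\pi y/\sin\pi y)\,\nu_t(dy)\to0$ for each $n\ge2$. Together with the constants, these integrands span the polynomials in $\cos\pi y$, which are dense in $C[0,1]$. Hence
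\begin{equation}\label{weak}
\nu_t(dy)-2\nu_t([0,1])\sin^2(\pi y)\,dy\ \to\ 0
\end{equation}
weakly, in probability, uniformly on $[S_N,T_N]$. In particular,
\[
D_\eta\le C_K\nu_t([1-2\eta,1])\le C_K\eta+o(1).
\]
With \eqref{scale}, this completes the proof of (i). With \eqref{conv}, it also shows that $\nu_t([0,1])=G(t)+o(1)$. Statement (ii) now follows from \eqref{weak} and the Lipschitz bound of Lemma~\ref{L-reg}, and \eqref{initial} follows from (i) and \eqref{short}.

For (iii), Lemma~\ref{L-dom} shows that the region $x_i\le\eta L$ contributes at most $C_K\eta^2$ to $D^a$. The formula for $D^a$ is then a consequence of \eqref{weak}. Finally, apply Lemma~\ref{L-front} with $\eta\le\de_*$ in place of $\de$. Its boundary term is controlled by \eqref{tails} and by (i) and (ii), used on $[S_N/2,T_N]$, and its initial term by Lemma~\ref{L-dom}. For each fixed $a$, and for $-L\le x_i\le\eta L$, we obtain
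\begin{align*}
u_i(t)&\le\{1+C_K\eta+o(1)\}U(x_i-a)\qquad\text{if }Y_N(t)\le a;\\
u_i(t)&\ge\{1-C_K\eta-o(1)\}U(x_i-a)\qquad\text{if }Y_N(t)\ge a .
\end{align*}
For $x_i>\eta L$, both $u_i$ and the wave are negligible. Since $Y_N\le C_K$, it suffices to let $a$ range over a fine finite grid, and then to take $\eta$ small.
\end{proof}

We can now identify the motion on the time scale $L^3$. Write $G^N(s):=G(t_1\vee sL^3)$.

\begin{prop}\label{P-levy}
Suppose that $D(0)$ is bounded. Then $G^N(0)$ is tight. Along any subsequence on which it converges in distribution to some $W$, the finite dimensional distributions of $G^N$ converge to those of $(We^{\la Y(s)},\,s\ge0)$, with $Y$ independent of $W$.
\end{prop}

\begin{proof}
Tightness, uniformly for $s$ in bounded intervals, follows from Proposition~\ref{P-tight}. Since $G\ge-CL^{-3}$, all limits are non-negative.

Let $\theta=e^{-\la a}$ and $g=e^{\la y}$. If we put $u=U(\cdot-y)$ in $Q_a$, and replace the sum by an integral, then \eqref{moments} gives the value
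\[
2\pi^2e^{\la(y-a)}\bigl\{\tfrac12\sigma^2(y-a)+\tfrac16c_*\bigr\}=\rho\,\theta g\{\log(\theta g)+\kappa\}.
\]
Replacing the sum by an integral is exactly the effect of averaging over a time interval of length $1/c$, during which the frame moves by one lattice spacing. Define the bounded continuous function
\[
B_\theta(g):=\rho\,\theta g\{\log(\theta g)+\kappa\}e^{-\theta g},
\]
with $B_\theta(g):=0$ for $g\le0$. For $t_1\le t\le\Theta L^3$, apply Proposition~\ref{P-eq} to the process restarted at $t-t_1$. Lemma~\ref{L-dom} dominates the terms of $Q_a$. It follows that the average of $H_aQ_a-B_\theta(G)$ over $[t,t+1/c]$ tends to zero in probability, uniformly in $t$. On $\Omega$, this quantity is bounded before $\tau_K$.

Fix $s_0\ge0$. Let $\Xi_N\in[0,1]$ be determined by the process up to time $t_1\vee s_0L^3$, and put $m^N_s(\cdot):=\ex[\Xi_N;\,G^N(s)\in\cdot\,]$. We use Lemma~\ref{L-mg} and the preceding paragraph up to $\tau_K$, and then let $K\to\infty$; this is permissible because $H_a$ and $B_\theta$ are bounded. The result is that
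\begin{equation}\label{forward}
\int e^{-\theta g}m_s^N(dg)-\int e^{-\theta g}m_{s_0}^N(dg)=\int_{s_0}^s\!\int B_\theta(g)\,m_{s'}^N(dg)\,ds'+o(1),
\end{equation}
locally uniformly in $s\ge s_0$. These Laplace transforms are thus asymptotically equicontinuous in $s$. Every subsequence therefore has a further subsequence along which all the $m_s^N$ converge weakly. The limits $m_s$ satisfy \eqref{forward} exactly, for all $\theta>0$.

For purely imaginary $p$ and for $g>0$,
\[
-\int_0^\infty\theta^{-p}\,\partial_\theta e^{-\theta g}\,d\theta=\Gamma(1-p)g^p,\qquad
-\int_0^\infty\theta^{-p}\,\partial_\theta B_\theta(g)\,d\theta=\Psi(p)\Gamma(1-p)g^p .
\]
Both integrals vanish if $g=0$, and the integrals of the absolute values are bounded uniformly in $g$. We may thus apply this operation to the limiting equation. Since $\Gamma(1-p)\ne0$, we conclude that
\[
\int_{(0,\infty)}g^p\,m_s(dg)=e^{(s-s_0)\Psi(p)}\int_{(0,\infty)}g^p\,m_{s_0}(dg).
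\]
Taking $p=0$ shows that the mass at zero is constant. Hence $m_s$ is obtained from $m_{s_0}$ by multiplying by an independent copy of $e^{\la Y(s-s_0)}$. Since $\Xi_N$ is arbitrary, the proposition follows by induction on the number of times considered.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $x^0=-L$. Then $D(0)=2Z_0$ and $H_a(0)=(1-V(a))^{Z_0}$. By \eqref{initial}, $G^N(0)$ converges in distribution to a random variable $W$ satisfying \eqref{Wdef}, and $\pr[W=0]=(1-\beta/b)^{Z_0}$.

On bounded time intervals, the total number of mutants converges to a linear birth and death process with rates $b$ and $b-\beta$. Hence $\liminf\pr[E_N^c]\ge\pr[W=0]$. Since $G^N(0)=0$ on $E_N^c$, it follows that $\pr[E_N]\to\pr[W>0]$, and that conditioning on $E_N$ becomes conditioning on $W>0$ in the limit. Now use Proposition~\ref{P-levy}, together with Proposition~\ref{P-eq}(iii) for the process restarted at $sL^3-t_1$.
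\end{proof}

\section{The long term speed}\label{speedsec}

To prove Theorem~\ref{speed}, we divide time into stages of length about $\Theta L^3$, and move the frame at the end of each. The expected move is $\mu\Theta$, up to an error that is bounded uniformly in $\Theta$. Letting $\Theta\to\infty$ after $N\to\infty$ then gives the theorem. Recall that the constants $C$ do not depend on $\Theta$.

\subsection{The upper bound}

Start from any state with $D(0)\le1$, and define $\xi:=\inf\{a\ge-A: D^a(\Theta L^3)\le1\}$. Here $A$ is so large that $\ex\max\{-A,Y(\Theta)\}\le\mu\Theta+1$. By Proposition~\ref{P-tight} and \eqref{shift}, $\xi$ has uniformly exponential tails. By Proposition~\ref{P-eq}(iii),
\[
\xi\le\max\{-A,Y_N(\Theta L^3)\}+C
\]
with probability tending to $1$. Also, $1-H_a(0)\le Ce^{-\la a/2}$ for $a\ge0$, so that \eqref{initial} gives $\ex\log^+W\le C$ for every limit $W$ of $G^N(0)$. Applying Proposition~\ref{P-levy} along subsequences, we find that $\ex\xi\le\mu\Theta+C$ for all large $N$, uniformly in the initial state.

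Move the frame by $\xi$, which restores the condition $D\le1$, and repeat. At the end of each stage, all mutants have $x_i\le L$. The strong law for martingales with bounded conditional variances gives
\[
\limsup_{t\to\infty}R^+(t)/t\le c+(\mu+C/\Theta)L^{-3}\quad\text{a.s.}
\]
Times within a stage cause no difficulty, because $R^+$ increases in unit steps at rate at most $N$.

\subsection{The lower bound}

Here we must keep track of a part of the population that is too large to be lost suddenly. Let $I:=[L/10,L/5]$, and define
\[
y(t):=\sup\Bigl\{a:\ \sum_{x_i-a\in I}e^{-\la a}w_i(t)\ge L^2\Bigr\}.
\]
This is an increasing function of the state, and the supremum is attained if it is finite. Call a state \emph{standard} if all its mutants have $x_i\in I$, and $L^2\le\sum_iw_i\le2L^2$. If $y$ is finite, we can reach a standard state by moving the frame by $y$ and deleting mutants.

A standard state has $D(0)\le C$ and $G(0)\ge1/C$. By \eqref{scale} and \eqref{initial}, it also has $G(S_N)-G(0)\to0$ in probability, whenever $L^2\ll S_N\ll L^3$.

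\begin{lem}\label{L-low}
Let $T_0:=L^2\lceil\Theta L\rceil$, and start from a standard state. Then the event $|y(T_0)|>L^2$ has negligible probability. The truncation $\xi$ of $y(T_0)$ to $[-L^2,L^2]$ has bounded second moment, and $\ex\xi\ge\mu\Theta-C$ for all large $N$.
\end{lem}

\begin{proof}
We first show that, from any state, $y(L^2)\ge y(0)-a_1$ except with negligible probability, where $a_1$ is a constant. Suppose that $y(0)=0$. Choose $0\le v(0)\le w(0)$, supported in $I$ and with total mass $L^2$. Let $v$ evolve according to the walk with jump rates $e^{\pm\la}$, killed when $x_i$ leaves $[L/20,L/4]$. Wherever $w_i\le v_i+1$ in this strip, $w_ih(u_i)$ is negligible. The maximum principle applied to \eqref{weq} thus shows that, on $\Omega$, $w(L^2)\ge v(L^2)$ up to a negligible error. By Donsker's theorem, $v(L^2)$ has mass at least $L^2/C$ in $[L/9,L/6]$, which proves the claim.

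Next, there are $a_2,\vartheta>0$ such that, from any state and for all large $N$,
\begin{equation}\label{stay}
\pr[\,y(jL^2)\ge y(0)-a_2\text{ for all }j\le\vartheta L\,]\ge1/2 .
\end{equation}
By monotonicity, it is enough to show that $y(jL^2)\ge-a_2$ for these $j$, with this probability, from a standard state. Proposition~\ref{P-eq}(i) and (ii) show that $y\ge-C$ throughout $[S_N,T_N]$ with probability tending to $1$, whenever $L^2\ll S_N\le T_N\ll L^3$. By a diagonal argument, the same holds with probability at least $3/4$ on $[j_0L^2,\vartheta L^3]$, for some fixed $j_0$ and $\vartheta$. The first paragraph deals with $j\le j_0$.

Observe $y$ at the multiples of $L^2$, and restart the argument whenever it is more than $a_2$ below its value at the previous restart. Except with negligible probability, each such fall is at most $a_1+a_2$. By \eqref{stay}, the number of restarts before $T_0$ has exponential tails. Hence
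\[
\pr[y(T_0)\le-a]\le C'e^{-\eta a}+\text{a negligible term},\qquad a\ge0,
\]
where $C'$ and $\eta>0$ may depend on $\Theta$. The upper tail is exponential by Proposition~\ref{P-tight}, because $y\ge a$ implies $D^a\ge1/C$. Finally, Propositions \ref{P-eq}(ii) and~\ref{P-levy} show that $y(T_0)$ is asymptotically stochastically larger than $Y(\Theta)-C$. Uniform integrability gives the bound on $\ex\xi$.
\end{proof}

Start the process from the step $u_i=\mathbf 1\{i\le0\}$. Couple it above a second process, which is reduced to a standard state at the beginning of each of $n:=\lceil L^7\rceil$ stages of length $T_0$, and put $T:=nT_0$. A standard state has a colony with $u_i\ge N^{-1/4}$. By Lemma~\ref{L-low} and Chebyshev's inequality, except with probability $O(L^{-7})$, there are therefore colonies $i_0\le0,i_1,\dots,i_n$ such that
\[
u_{i_m}(mT_0)\ge N^{-1/4},\qquad |i_{m+1}-i_m|\le CT_0,\qquad i_n\ge cT+n(\mu\Theta-C).
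\]
Appendix~\ref{behind} shows that the wild type then disappears behind these colonies: except with negligible probability, $R^-(T+L^4)\ge i_n-L^2$. It also shows that the exceptional event costs at most $O(L^{-7}T)$ in expectation. Hence
\[
\frac{\ex R^-(T+L^4)}{T+L^4}\ \ge\ c+(\mu-C/\Theta)L^{-3}.
\]

Now take any state with $R^-(0)$ finite, and at each multiple of $T+L^4$ delete all the mutants to the right of $R^-$. This gives a smaller process, in which $R^-$ has independent and identically distributed increments over these intervals. Since $R^-$ decreases in unit steps at rate $O(N)$, apart from those caused by wild type births and deaths, which cannot move it to the left, the strong law of large numbers gives
\[
\liminf_{t\to\infty}R^-(t)/t\ge c+(\mu-C/\Theta)L^{-3}\quad\text{a.s.}
\]
This completes the proof of Theorem~\ref{speed}.\qed

\section{The genealogy}\label{genesec}

We prove Theorem~\ref{gene} by following inherited labels forwards in time. This rests on the duality between coalescents and label frequencies of Bertoin and Le Gall (2003).

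Give each mutant a neutral label $j$ from a finite set. Let $u^j$, $w^j$ and $G^j$ be the contributions of label $j$ to $u$, $w$ and $G$, and write $p_j:=G^j/G$. Then $w^j$ satisfies \eqref{weq}, with the same potential $h(u_i)$ and with its own martingales, which we include in the definition of $\Omega$.

Let $H_{\mathbf a}$ be the product in which mutants with label $j$ use the shift $a_j\in(-\infty,\infty]$. Formula \eqref{gen} is a sum over the mutants, and its errors were estimated in absolute value. Hence Lemma~\ref{L-mg} holds for $H_{\mathbf a}$, with $Q_a$ replaced by $\sum_jQ^j_{a_j}$, where $Q^j$ is defined using $w^j$. The bounds \eqref{absorb} and \eqref{qv}, and the proof of Lemma~\ref{L-reg}, apply to each label. So, therefore, do Proposition~\ref{P-eq}(i) and (ii), and \eqref{initial}.

The labels are also well mixed in the crowded colonies. Work on the event that $G$ is bounded below, fix $\eta>0$, evaluate $p_j$ at time $t_1/2$, and put
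\[
v_i:=(|w_i^j-p_jw_i|-\eta w_i)_+ .
\]
Ignoring the noise, $v$ is a maximum of solutions of the linear equation \eqref{weq}, and so is a subsolution. By (ii), with probability tending to $1$, it vanishes for $L/8\le x_i\le L/4$ and $t_1/2\le t\le2t_1$. Hence \eqref{decay} shows that $v$ is negligible for $|x_i|\le L/8$ and $t_1\le t\le2t_1$. At such times, $u_i^j=p_ju_i+o(1)$ for bounded $x_i$, and $Q^j_a=p_jQ_a+o(1)$. When $G$ is small, all the $Q_a^j$ are small, by (iii) and Lemma~\ref{L-dom}.

The proof of Proposition~\ref{P-levy} now gives \eqref{forward} for the vector $(G^j)$, with $e^{-\theta g}$ replaced by $e^{-\sum\theta_jg_j}$, and with $B_\theta$ replaced by
\[
\rho\sum_j\theta_jg_j\{\log\theta_j+\log g+\kappa\}\,e^{-\sum\theta_jg_j},\qquad g:=\sum_jg_j .
\]
Let $\mathbf n=(n_j)$ have sum $n\ge1$. Apply $\prod_j(-\partial/\partial\theta_j)^{n_j}$ to the limiting equation, set all the $\theta_j$ equal to $\theta$, and integrate with respect to $\theta^{n-1}d\theta/(n-1)!$. As before, the integrals of the absolute values are bounded uniformly in $(g_j)$. For $g>0$, the exponential becomes $p^{\mathbf n}:=\prod_j(g_j/g)^{n_j}$. On the right hand side, we use
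\[
(-d/d\theta)^m(\theta\log\theta)=(m-2)!\,\theta^{1-m},\qquad m\ge2 .
\]
The terms in which at most one derivative falls on the factor in front of the exponential add up to $-\rho(n-1)p^{\mathbf n}$. The drift of $p^{\mathbf n}$ in the limit is therefore
\begin{equation}\label{dual}
\rho\sum_j\sum_{m=2}^{n_j}\binom{n_j}m\frac{(m-2)!\,(n-m)!}{(n-1)!}\,p^{\mathbf n-(m-1)e_j}\ -\ \rho(n-1)p^{\mathbf n}.
\end{equation}
The moments of order at most $n$ thus satisfy a finite linear system of differential equations. The coalescent of Theorem~\ref{gene} has total merger rate $\rho(n-1)$ when there are $n$ blocks. Hence the same system is satisfied by the probabilities of the sample's labels, when the coalescent is run backwards and its blocks are labelled independently according to the initial frequencies.

Now fix times $0<s_1<\dots<s_q<s$. At each time $s_lL^3$, give every mutant an independent mark, uniform on $\{1,\dots,J\}$, and let its label be the list of all the marks that it has received or inherited. By \eqref{weak}, the largest contribution of any one mutant to $G$ at these times tends to zero in probability. Each $G^j$ is therefore split into $J$ asymptotically equal parts. By \eqref{scale} and \eqref{initial}, these parts are asymptotically unchanged after a further time $t_1$.

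At time $sL^3$, the sampled colony has $|x_i|\le1$. Conditional on $E_N$, it contains a number of mutants of order $N$, with label frequencies $p_j+o(1)$. Apply \eqref{dual} to each time interval in turn, starting with the last. This shows that the sampled labels converge in distribution to those obtained by giving independent marks to the blocks of the coalescent at the times $s-s_l$. In both systems, the marks determine the $q$ partitions, except with probability at most $qn^2/J$. Letting $J\to\infty$ proves Theorem~\ref{gene}.\qed

\appendix
\section{The tails of the waves}\label{waves}

Write $\widehat F(\theta):=\int e^{\theta x}F(x)\,dx$. The equation for $U$ gives
\begin{equation}\label{laplace}
\{\Lambda(\theta)-c_*\theta\}\widehat U(\theta)=\widehat{Uh(U)}(\theta),\qquad 0<\operatorname{Re}\theta<\la .
\end{equation}
The right hand side is analytic for $0<\operatorname{Re}\theta<2\la$, and is positive at $\la$. Integration by parts shows that it is $O(1/|\operatorname{Im}\theta|)$ on closed substrips.

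At $\theta=\la+\mathrm{i}v$, the factor in braces equals $\sigma^2(\cos v-1)+\mathrm{i}c_*(\sin v-v)$, which vanishes only at $v=0$. This factor grows like $|\operatorname{Im}\theta|$ in vertical strips. Its only zero in some strip around $\operatorname{Re}\theta=\la$ is therefore the double zero at $\la$. Moving the contour in the inversion formula across this zero gives
\[
U(x)=(Ax+B)e^{-\la x}+O(e^{-\la'x}),
\]
with $A>0$ and $\la'>\la$. A translation makes $B=0$, and the equation for $U$ then yields the expansion of $U'$. The same argument applies to $V$. Finally, put $\theta=\la-z$ in \eqref{laplace}. The left hand side becomes
\[
\bigl\{\tfrac12\sigma^2z^2-\tfrac16c_*z^3+O(z^4)\bigr\}\{A_Uz^{-2}+O(1)\},
\]
and comparing coefficients gives \eqref{moments}.

\section{Behind the front}\label{behind}

We justify the two claims used at the end of Section~\ref{speedsec}, for the process started from $u_i=\mathbf 1\{i\le0\}$. Since $f\ge0$, the process $e^{-2t}\sum_ie^{-i}(1-u_i(t))$ is a supermartingale. Hence
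\begin{equation}\label{left}
\pr\Bigl[\,\inf_{s\le t}R^-(s)\le-2t-\log N-a\Bigr]\le Ce^{-a},\qquad a\ge0 .
\end{equation}
This bounds the cost of the exceptional event. It also shows that, except with negligible probability, no colony $i\le-L^{11}$ contains a wild type individual before time $T+L^4$.

Next, on $\Omega$ (with $x^0=0$), and for $|i|\le L^{11}$,
\begin{equation}\label{seed}
u_i(t)\ge N^{-1/4}\quad\text{implies}\quad u_j(t')\ge\tfrac12\quad\text{whenever }t+C(L+|j-i|)\le t'\le L^{11}.
\end{equation}
To prove this, let $\psi_j:=\cos\{\pi(j-i)/2m\}$ for $|j-i|\le m$, and $\psi_j:=0$ otherwise. Take $m$ so large that $\Delta\psi\ge-\beta\psi/4$, and take $\de\le1/2$ with $h(\de)\le\beta/4$. As long as $u\le\de$ on the support of $\psi$, the sum $\sum_j\psi_ju_j$ grows at exponential rate at least $\beta/2$, apart from a martingale term of order $N^{-2/5}$. So $u_j\ge\de$ for some $j$ with $|j-i|\le m$, within a time $CL$.

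The function $\varepsilon\psi$ is a stationary subsolution of the deterministic equation for $\varepsilon\le\de$. The solution started from it increases to a stationary solution, which is concave, bounded and non-zero, and is therefore equal to $1$. It follows that there is a fixed $t_0$ such that the deterministic solution started from $\de e_j$ exceeds $3/4$ at $j$ and $j\pm1$ at all times after $t_0$. On $\Omega$, Gronwall's inequality and the comparison principle show that $u$ exceeds $1/2$ in these colonies after any elapsed time in $[t_0,2t_0]$. Iterating gives \eqref{seed}.

Apply \eqref{seed} to $i_0,\dots,i_n$, and to the colonies that are initially full. It shows that $u_j\ge1/2$ for all $j\le i_n$, throughout $[T+L^4/2,T+L^4]$. Now $f(u)\ge\eta(1-u)$ for $u\ge1/2$, for some $\eta>0$. Choose $\varepsilon>0$ with $2\cosh\varepsilon-2\le\eta/2$, and put
\[
F:=\sum_j(1-u_j)\min\{1,e^{-\varepsilon(j-i_n+L^2)}\}.
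\]
At time $T+L^4/2$, we have $F\le L^{12}$. As long as $u_j\ge1/2$ for all $j\le i_n$, we have $\cA F\le-\eta F/2+Ce^{-\varepsilon L^2}$. Hence the event that this condition holds throughout the interval, and that $F(T+L^4)\ge1/N$, has negligible probability. If $F<1/N$, then $R^-\ge i_n-L^2$, as required.

\end{document}
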